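\documentclass[reqno,oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbf{C}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\N{\mathbf{N}}
\def\F{\mathbf{F}}
\def\bfk{\mathbf{k}}
\def\Cl{\mathsf{C}}
\def\fa{\mathfrak{a}}
\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\numberwithin{equation}{section}

\begin{document}

\title{Intermediate growth in Noetherian algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that finitely generated Noetherian algebras can have intermediate growth in every
characteristic, and that they realize a continuum of growth types. Over any countable field, and for
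every real number $\alpha$ in $[1/2,1)$, there is a finitely generated simple Noetherian domain of
growth $\exp(n^\alpha)$. There is also a Noetherian domain with three generators, growth
$\exp(\sqrt n)$, and arbitrarily long chains of prime ideals.
\end{abstract}

\maketitle

\section{Introduction}

Fix a field $\bfk$. This paper is concerned with the growth of finitely generated $\bfk$-algebras which
are Noetherian, by which we mean left and right Noetherian. We construct such algebras with prescribed
intermediate growth. The construction has three ingredients: (1) the Clifford algebra of a generic
quadratic form of infinite rank, which is a division ring; (2) a family of such forms which is
compatible with a shift of the variables, and in which one can store an arbitrary sequence of scalars;
(3) a count of weighted monomials, which converts the positions of these scalars into a growth function.

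\subsection{Growth}

For two non-decreasing functions on $\N$, the notation $f\preceq g$ means that there is an integer $C$
with $f(n)\le g(Cn)$ for all large $n$, and $f\simeq g$ means that both $f\preceq g$ and $g\preceq f$ hold.
Thus $\exp(cn^\alpha)\simeq\exp(n^\alpha)$ for all $c,\alpha>0$, while different exponents $\alpha$ give
different classes.

\begin{defi}
Let $A$ be a $\bfk$-algebra, generated by a finite-dimensional subspace $U$ that contains $1$. The
{\bf growth} of $A$ is the $\simeq$-class of the function
\[
\gamma_A(n)=\dim_\bfk (U^n).
\]
It is {\bf intermediate} if $\gamma_A$ is not bounded by a polynomial and $\gamma_A(n)^{1/n}$ tends to $1$.
\end{defi}

This class does not depend on $U$ (see \cite{KL}).

\begin{eg}
Commutative algebras, Weyl algebras, and enveloping algebras of finite-dimensional Lie algebras have
polynomial growth. The group algebra of a polycyclic group is Noetherian, and its growth is polynomial
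or exponential by a theorem of Wolf \cite{Wolf}.
\end{eg}

\begin{eg}
Smith \cite{Smith} found domains of intermediate growth among the enveloping algebras of
infinite-dimensional Lie algebras, and many growth types occur in this class \cite{Petrogradsky}.
Conjecturally, none of these algebras is Noetherian; Sierra and Walton \cite{SW} proved this for the
positive Witt algebra, whose enveloping algebra has growth $\exp(\sqrt n)$.
\end{eg}

\subsection{Growth of Noetherian algebras}

These examples lead to the analogue of Milnor's problem on the growth of groups: {\sl can a finitely
generated Noetherian algebra have intermediate growth, and which growth types occur?}

In characteristic $p$, an algebra that Resco and Small \cite{RS} built for another purpose, over the
field $\F_p(t_0,t_1,\dots)$, has growth $\exp(\sqrt n)$ (see \S~\ref{par:RS}). It comes from a derivation
of an infinite, purely inseparable extension. In characteristic zero, a $\bfk$-linear derivation of a field
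kills every element which is algebraic over $\bfk$, and we know of no earlier example. Nor do we know of
an uncountable family of growth types in any characteristic.

\begin{thm}\label{thm:main}
Let $\bfk$ be a finite or countable field, and let $\alpha$ be a real number with $1/2\le\alpha<1$. There
is a finitely generated $\bfk$-algebra $A$ such that
\begin{itemize}
\item $A$ is a simple Noetherian domain of finite global dimension;
\item the growth of $A$ is $\exp(n^\alpha)$.
\end{itemize}
If $\alpha\le 2/3$, one can take for $A$ a principal left and right ideal domain with three generators.
\end{thm}

The theorem applies in particular to $\Q$, to $\overline{\Q}$, and to finite fields. The exponent $1/2$
cannot be lowered by a construction of the same kind (Remark~\ref{rem:half}). The growth may also
oscillate between two exponents (\S~\ref{par:oscillation}).

Two cases are not settled here. Stephenson and Zhang \cite{SZ} proved that connected graded Noetherian
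algebras have subexponential growth, and it is not known whether their growth is always polynomial; our
algebras are not of this type. Moreover, the hypothesis on $\bfk$ is needed by our method. Our algebras
contain a field which is not finitely generated over $\bfk$, and Bell \cite{Bell} proved that this cannot
happen in a finitely generated Noetherian domain over an uncountable, algebraically closed field.

\begin{que}\
 
(A) Is there a finitely generated Noetherian $\C$-algebra of intermediate growth?

(B) Can the growth of a Noetherian algebra be intermediate and strictly smaller than $\exp(\sqrt n)$?
\end{que}

\subsection{Centers and prime ideals}

In a Noetherian algebra of polynomial growth, the length of a chain of prime ideals is at most the
Gelfand--Kirillov dimension (see \cite[Chapter~3]{KL}). At growth $\exp(\sqrt n)$ there is no bound at
all, because the division ring in our construction can be replaced by an order over an arbitrary
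Noetherian base.

\begin{thm}\label{thm:center}
Let $\bfk$ be a finite or countable field, and let $R$ be a countable, commutative, Noetherian domain
containing $\bfk$. There is a Noetherian $\bfk$-algebra $A$, with three generators and growth
$\exp(\sqrt n)$, which contains $R$ in its center and has the following property: for every prime ideal
$\fp$ of $R$, the ring $A/\fp A$ is a domain and $\fp A\cap R=\fp$.
\end{thm}

Nagata's Noetherian domain of infinite dimension is a localization of $\bfk[x_1,x_2,\dots]$
(see \cite[Appendix, Example~1]{Nagata}). Taking it for $R$, we obtain {\sl a finitely generated
Noetherian domain of intermediate growth which contains arbitrarily long chains of prime ideals.}

\subsection{Remarks on earlier work}

Adjoining a shift derivation to an infinitely generated ring of coefficients is the idea of Resco and
Small \cite{RS}; see \cite{Bell} for related examples. Storing a sequence of central elements as
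commutators of shifted generators goes back to the center-by-metabelian groups of Hall \cite{Hall}, and
Irving \cite{Irving} constructed finitely generated simple Ore domains with large centers. The new point
is to use anticommutators. A Weyl algebra on infinitely many generators is never Noetherian, whereas a
Clifford algebra can be a division ring, and this can be achieved while leaving an infinite family of its
structure constants completely free.

\section{Weights and growth of monomials}\label{par:weights}

Consider a set of letters, each with a {\bf weight} in $\{1,2,\dots\}$, such that the number $N(m)$ of
letters of weight at most $m$ is finite for every $m$. The weight of a monomial is the sum of the weights
of its letters, counted with multiplicities. Denote by $P(n)$ the number of commutative monomials of
weight at most $n$, and by $Q(n)$ the number of those which are square free. The following estimate is
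standard in the theory of partitions.

\begin{lem}\label{lem:count}
Let $\beta>0$ and $\alpha=\beta/(\beta+1)$.
\begin{enumerate}
\item If $N(m)\le Cm^\beta$ for all $m\ge1$, then $P\preceq\exp(n^\alpha)$.
\item If $N(m)\ge cm^\beta$ for some $c>0$ and all large $m$, then $Q\succeq\exp(n^\alpha)$.
\end{enumerate}
\end{lem}

\begin{proof}
List the weights in non-decreasing order, $w_1\le w_2\le\cdots$. In case (1), we have
$j\le N(w_j)\le Cw_j^\beta$. The function $\varphi(u)=-\log(1-e^{-u})$ is decreasing, so for every $s>0$
\[
\log P(n)\le sn+\sum_j\varphi(sw_j)\le sn+Cs^{-\beta}\int_0^\infty\varphi(y^{1/\beta})\,dy .
\]
The integral converges, and we take $s=n^{-1/(\beta+1)}$. In case (2), $w_j\le C'j^{1/\beta}$ for some
$C'$. The $2^r$ square free monomials in the first $r$ letters have weight at most
$C'r^{1+1/\beta}=C'r^{1/\alpha}$, and the conclusion follows.
\end{proof}

\section{Generic Clifford algebras}\label{par:clifford}

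\subsection{Clifford algebras}

Let $K$ be a commutative ring, $V$ a free $K$-module with basis $(v_n)_{n\ge1}$, and $q$ a quadratic
form on $V$. Set $b(u,v)=q(u+v)-q(u)-q(v)$. The {\bf Clifford algebra} $\Cl$ is the quotient of the
tensor algebra of $V$ by the relations $v^2=q(v)$; they imply
\[
uv+vu=b(u,v).
\]
Denote by $\Cl_n$ the $K$-subalgebra generated by $v_1,\dots,v_n$, so that $\Cl_0=K$. We use the following
facts, which hold in all characteristics (see \cite[\S~9]{Bourbaki}).
\begin{itemize}
\item The monomials $v_{i_1}\cdots v_{i_r}$ with $i_1<\dots<i_r$ form a basis of $\Cl$ over $K$. In
particular, $\Cl$ and the algebras $\Cl_m$ with $m\ge n$ are free left $\Cl_n$-modules, with a basis that
contains $1$.
\item The construction commutes with a change of the base ring.
\item There is an automorphism $\iota$ of $\Cl$ with $\iota(v)=-v$ on $V$, and an anti-automorphism
which is the identity on $V$.
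\end{itemize}
We denote by $E_n$ the finite set of scalars
\begin{equation}\label{eq:En}
E_n=\{q(v_i)\,;\ i<n\}\cup\{b(v_i,v_j)\,;\ i<j\le n\}.
\end{equation}
Together with $q(v_n)$, they determine $\Cl_n$.

\subsection{Induction of simple modules}

In this paragraph, $K$ is a field.

\begin{defi}
The form $q$ is {\bf generic in rank $n$} if there is a subfield $K'$ of $K$, containing $E_n$, such that
$t=q(v_n)$ is transcendental over $K'$ and $K=K'(t)$.
\end{defi}

\begin{lem}\label{lem:simple}
If $q$ is generic in rank $n$ and $M$ is a simple right $\Cl_{n-1}$-module, then
$M\otimes_{\Cl_{n-1}}\Cl_n$ is a simple right $\Cl_n$-module.
\end{lem}

\begin{proof}
Let $\Cl'$ be the $K'$-subalgebra generated by $v_1,\dots,v_{n-1}$. It is finite-dimensional, and
$\Cl_{n-1}=\Cl'\otimes_{K'}K$. Set $v=v_n$. We have
\begin{equation}\label{eq:ore}
vc-\iota(c)v\in\Cl'\qquad\text{for all }c\in\Cl',
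\end{equation}
because this holds for $c=v_1,\dots,v_{n-1}$ and is preserved by $K'$-linear combinations and by
products. Since $v^2=t$, the subspace
\[
T=\Cl'[t]\oplus\Cl'[t]\,v=\bigoplus_{j\ge0}\Cl'v^j
\]
is a subring of $\Cl_n$, and $\Cl_n=T\otimes_{K'[t]}K$.

Let $M'$ be a simple right $\Cl'$-module, and consider the $T$-module
\[
W=M'\otimes_{\Cl'}T=\bigoplus_{j\ge0}M'\otimes v^j .
\]
It is free over $K'[t]$. Let $W'$ be a non-zero submodule, and let $x\otimes v^j$ be the leading term of a
non-zero element of $W'$. By~\eqref{eq:ore}, multiplication by $cv^i$, with $c\in\Cl'$, gives an element
of $W'$ of degree at most $j+i$ whose term of degree $j+i$ is $x\iota^j(c)\otimes v^{j+i}$. Since
$x\Cl'=M'$, the quotient $W/W'$ is spanned by elements of degree less than $j$. It is therefore
finite-dimensional over $K'$, hence torsion over $K'[t]$. This shows that
\[
W\otimes_{K'[t]}K=(M'\otimes_{K'}K)\otimes_{\Cl_{n-1}}\Cl_n
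\]
is a simple $\Cl_n$-module. As $\Cl_n$ is free over $\Cl_{n-1}$, the module $M'\otimes_{K'}K$ is simple
too. Thus, a composition series of the right module $\Cl'$ gives, after extension of scalars, a
composition series of $\Cl_{n-1}$. Consequently every simple right $\Cl_{n-1}$-module is of the form
$M'\otimes_{K'}K$, and the lemma is proved.
\end{proof}

\begin{pro}\label{pro:generic}
Assume that $q$ is generic in every rank $n>n_0$. For every simple right $\Cl_{n_0}$-module $M$, the
$\Cl$-module $M\otimes_{\Cl_{n_0}}\Cl$ is simple. In particular, if $q$ is generic in every rank, then
$\Cl$ is a division ring.
\end{pro}

\begin{proof}
This module is the increasing union of the modules $M\otimes_{\Cl_{n_0}}\Cl_n$, which are simple by
Lemma~\ref{lem:simple}. So, the submodule generated by a non-zero element contains $M\otimes1$, and is the
whole module. For $n_0=0$ and $M=K$, we find that $\Cl$ has no proper, non-zero right ideal.
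\end{proof}

\section{Derivations and finite generation}\label{par:construction}

In this section, we attach a finitely generated algebra to a ring of scalars and an enumeration of its
elements.

\subsection{The data}\label{par:data}

\subsubsection{Multi-indices}
Fix $d\ge1$. Denote by $\epsilon_1,\dots,\epsilon_d$ the standard basis of $\N^d$, and by $|I|$ the sum of
the entries of $I\in\N^d$. We order $\N^d$ first by $|I|$ and then lexicographically. This total order $<$
is compatible with addition, and each element has finitely many predecessors.

\subsubsection{Scalars}
Let $R$ be a commutative domain containing $\bfk$, and let $K$ be the localization of $R[t_1,t_2,\dots]$
at a multiplicative set $\Sigma$ that does not contain $0$. We say that $t_m$ is {\bf new} for a subset
$E$ of $K$ if every element of $E$ is a fraction $g/h$ with $g,h\in R[t_1,\dots,t_{m-1}]$ and
$h\in\Sigma$. If $E$ is finite, this holds for all large $m$. We assume that we are given
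\begin{itemize}
\item commuting $\bfk$-linear derivations $\delta_1,\dots,\delta_d$ of $K$ that kill all the $t_m$;
\item a family $(c_J)_{J\in\N^d}$ in which {\sl every element of $K$ occurs}.
\end{itemize}
We write $\delta^I=\delta_1^{i_1}\cdots\delta_d^{i_d}$ for $I=(i_1,\dots,i_d)$.

\subsubsection{Vectors}
Let $V$ be the free $K$-module with basis $e_I$, $f_I$, for $I\in\N^d$. If $I_1<I_2<\cdots$ is the list of
the elements of $\N^d$, we set $v_{2n-1}=e_{I_n}$ and $v_{2n}=f_{I_n}$. Extend each $\delta_i$ to $V$ by the
Leibniz rule and the formulas
\[
\delta_i(e_I)=e_{I+\epsilon_i},\qquad\delta_i(f_I)=f_{I+\epsilon_i}.
\]

\subsection{An invariant quadratic form}\label{par:form}

On families of scalars indexed by $\N^d$, let $\delta_i$ act term by term, and let $\tau_i$ be the shift
$(\tau_ic)_J=c_{J+\epsilon_i}$. These operators commute. Define
\begin{equation}\label{eq:cIJ}
c_{I,J}=\bigl((\delta-\tau)^Ic\bigr)_J=\sum_{L+L'=I}(-1)^{|L|}\binom{I}{L}\delta^{L'}(c_{J+L}).
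\end{equation}
Then $c_{0,J}=c_J$ and $\delta_i(c_{I,J})=c_{I+\epsilon_i,J}+c_{I,J+\epsilon_i}$.

Let $(a_I)$ and $(a'_I)$ be two families of elements of $\{0,t_1,t_2,\dots\}$. Define a bilinear form $B$
on $V$ by
\begin{equation}\label{eq:B}
\begin{aligned}
B(e_I,e_J)&=(-1)^{|I|}a_{I+J}, &\qquad B(e_I,f_J)&=c_{I,J},\\
B(f_I,f_J)&=(-1)^{|I|}a'_{I+J}, &\qquad B(f_I,e_J)&=0,
\end{aligned}
\end{equation}
and set $q(v)=B(v,v)$, so that $b(u,v)=B(u,v)+B(v,u)$. The identity
$\delta_iB(u,v)=B(\delta_iu,v)+B(u,\delta_iv)$ holds on basis vectors, hence on all of $V$. It gives
\begin{equation}\label{eq:invariance}
\delta_i(q(v))=b(\delta_iv,v)\qquad\text{for all }v\in V.
\end{equation}

\begin{lem}\label{lem:choice}
One can choose $(a_I)$ and $(a'_I)$ in such a way that $q(v_n)=\pm t_{m_n}$ for all $n$, where
$m_1<m_2<\cdots$ and $t_{m_n}$ is new for the set $E_n$ of Equation~\eqref{eq:En}.
\end{lem}

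\begin{proof}
Put $a_I=a'_I=0$ when $I\notin2\N^d$. We have $q(e_I)=\pm a_{2I}$ and $q(f_I)=\pm a'_{2I}$, and we choose
these values one after the other, in the order of the basis $(v_n)$.

Suppose that $v_n$ is $e_I$ or $f_I$. If $J<J'\le I$ and $J+J'=2H$, then $H<I$. Thus, $b(e_J,e_{J'})$ and
$b(f_J,f_{J'})$ are integral multiples of values that have already been chosen. The scalars
$b(e_J,f_{J'})=c_{J,J'}$ do not depend on our choices. Hence the finite set $E_n$ is already determined,
and we can take for $a_{2I}$ (resp. $a'_{2I}$) a variable $t_{m_n}$ of large enough index.
\end{proof}

From now on we make such a choice, and $\Cl$ is the Clifford algebra of $q$.

\subsection{The algebra $A$}\label{par:algebra}

Each $\delta_i$ extends to a derivation of the tensor algebra of $V$ over $K$. By
Equation~\eqref{eq:invariance}, it maps $v\otimes v-q(v)$ to
$\delta_iv\otimes v+v\otimes\delta_iv-b(\delta_iv,v)$, which lies in the ideal of relations. We obtain
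derivations $\delta_1,\dots,\delta_d$ of $\Cl$; they commute, since they commute on $K$ and on $V$. Define
\begin{equation}
A=\Cl[\partial_1,\dots,\partial_d]
\end{equation}
to be the corresponding ring of differential operators. It is the free left $\Cl$-module on the monomials
$\partial^I$, with $\partial_i\partial_j=\partial_j\partial_i$ and $\partial_ic-c\partial_i=\delta_i(c)$ for
$c\in\Cl$. We recall the following properties of such rings
(see \cite[Theorems~1.2.9 and~7.5.3]{MR}).
\begin{itemize}
\item If $\Cl$ is Noetherian (resp. a domain), so is $A$.
\item If $\Cl$ is a division ring, the global dimension of $A$ is at most $d$. If moreover $d=1$, all left
and right ideals of $A$ are principal.
\end{itemize}
Let $U$ be the $\bfk$-subspace of $A$ spanned by $1$, $e_0$, $f_0$, and $\partial_1,\dots,\partial_d$.

\begin{lem}\label{lem:generation}
For all $I$ and $J$, the vectors $e_I$ and $f_I$ are in $U^{|I|+1}$, and $\delta^I(c_J)$ is in
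$U^{|I|+|J|+2}$. The subspace $U$ generates the $\bfk$-algebra $A$.
\end{lem}

\begin{proof}
The commutator with $\partial_i$ maps $U^n$ into $U^{n+1}$, and $c_J=e_0f_J+f_Je_0$. This proves the first
assertion. The second one follows, because every element of $K$ is one of the $c_J$.
\end{proof}

\begin{pro}\label{pro:ring}
If $K$ is the field of fractions of $R[t_1,t_2,\dots]$, then $\Cl$ is a division ring and $A$ is a simple
Noetherian domain.
\end{pro}

\begin{proof}
By Lemma~\ref{lem:choice}, $q$ is generic in every rank $n$: take for $K'$ the subfield generated by $R$
and the variables $t_m$ with $m\ne m_n$. Proposition~\ref{pro:generic} shows that $\Cl$ is a division
ring, so $A$ is a Noetherian domain.

In a non-zero two-sided ideal of $A$, choose a non-zero element $u=\sum_{I\le H}u_I\partial^I$ with $H$ as
small as possible. We may assume $u_H=1$. For $c\in\Cl$, the element $uc-cu$ is in the ideal and involves
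only the $\partial^I$ with $I<H$, so it vanishes. Its constant term, for $c=e_J$, gives
\[
e_{H+J}+\sum_{I<H}u_Ie_{I+J}=e_Ju_0 .
\]
Suppose that $H\ne0$. Write $e_{H+J}=v_n$, and take $J$ so large that all the $u_I$ are in $\Cl_{n-1}$.
The vectors $e_{I+J}$ with $I<H$, among which is $e_J$, precede $v_n$. Hence $v_n\in\Cl_{n-1}$, a
contradiction. Thus $H=0$ and $u=1$.
\end{proof}

\subsection{An upper bound on the growth}\label{par:upper}

We return to an arbitrary localization $K$. Consider the following indexed family of letters:
\begin{center}
\begin{tabular}{c|c|c|c|c}
letter & $\partial_i$ & $e_I,\ f_I$ & $a_I,\ a'_I$ & $\delta^I(c_J)$, if it is not $0$\\ \hline
weight & $1$ & $|I|+1$ & $|I|+2$ & $|I|+|J|+2$
\end{tabular}
\end{center}
Letters with different indices are regarded as distinct, even if they are equal in $A$. Let $P$ be the
counting function of Section~\ref{par:weights} for this family.

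\begin{pro}\label{pro:upper}
For every $n$, $\dim_\bfk(U^n)\le P(n)$.
\end{pro}

\begin{proof}
Let $y$ and $z$ be letters, of weights $w$ and $w'$. We claim that one of the two elements $yz\pm zy$ is an
integral combination of letters of weight $w+w'$. If $y$ and $z$ are vectors, then $yz+zy=b(y,z)$, and the
claim follows from Equations~\eqref{eq:cIJ} and~\eqref{eq:B}. If one of them is $\partial_i$, their
commutator is $0$ or, up to sign, a letter of weight $w+w'$. In all other cases they commute.

Fix a total order on the letters. By induction on the number of factors, and then on the number of
inversions, every product of letters is an integral combination of ordered products of the same total
weight. Since $U$ is spanned by $1$ and by letters of weight $1$, the space $U^n$ is contained in the span
of the ordered products of weight at most $n$.
\end{proof}

\section{Every exponent in $[1/2,1)$ occurs}\label{par:exponents}

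We now prove Theorem~\ref{thm:main}. In this section, $K$ is the field of fractions of
$R[t_1,t_2,\dots]$. The ring-theoretic assertions are given by \S~\ref{par:algebra}, and it remains to
choose the data of \S~\ref{par:data} and to compute the growth.

\subsection{The exponent $1/2$}\label{par:half}

Take $R=\bfk$, $d=1$, and $\delta_1=0$ on $K$. Since $K$ is countable, we can choose an enumeration
$(c_j)_{j\ge0}$ of its elements. The letters $\delta_1^i(c_j)$ with $i\ge1$ vanish, so there are at most
five letters of each weight. Proposition~\ref{pro:upper} and Lemma~\ref{lem:count}(1) give
$\gamma_A\preceq\exp(\sqrt n)$.

The increasing products of the vectors $e_i$ are linearly independent, and $e_i$ is in $U^{i+1}$.
Lemma~\ref{lem:count}(2) gives $\gamma_A\succeq\exp(\sqrt n)$.

\subsection{Larger exponents}\label{par:larger}

\subsubsection{Differential indeterminates}\label{par:indeterminates}
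Let $R$ be the polynomial ring over $\bfk$ in variables $x_{j,I}$, for $j\ge1$ and $I\in\N^d$. Define the
derivations of $K$ by
\[
\delta_i(x_{j,I})=x_{j,I+\epsilon_i},\qquad\delta_i(t_m)=0.
\]
Let $(y_j)_{j\ge1}$ be an enumeration of the countable field $K$. Given an infinite subset
$S=\{J_1<J_2<\cdots\}$ of $\N^d$, set
\begin{equation}
c_{J_{2j-1}}=y_j,\qquad c_{J_{2j}}=x_{j,0},\qquad c_J=0\quad\text{for }J\notin S.
\end{equation}
Give the pair $(I,J)$ the weight $|I|+|J|+2$. Let $P_S(n)$ be the number of monomials of weight at most $n$
in the letters $\partial_i$, $e_I$, $f_I$, $a_I$, $a'_I$ and the pairs $(I,J)\in\N^d\times S$. Let $Q_S(n)$
be the number of square free monomials of weight at most $n$ in the pairs $(I,J_{2j})$. Then
\begin{equation}\label{eq:sandwich}
Q_S(n)\le\dim_\bfk(U^n)\le P_S(n).
\end{equation}
Indeed, the upper bound is Proposition~\ref{pro:upper}. The lower bound follows from
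Lemma~\ref{lem:generation}, because the elements $\delta^I(c_{J_{2j}})=x_{j,I}$ are algebraically
independent over $\bfk$.

\subsubsection{Choice of $d$ and $S$}
Let $1/2<\alpha<1$, and set $\beta=\alpha/(1-\alpha)>1$. The integer $d=\lceil\beta/2\rceil$ satisfies
$d<\beta\le2d$, and it is equal to $1$ when $\alpha\le2/3$. Set $\theta=\beta-d$, so that $0<\theta\le d$.
Recall that $I_1<I_2<\cdots$ is the list of all elements of $\N^d$, and define
\[
J_j=I_{\lfloor j^{d/\theta}\rfloor}.
\]
This sequence is strictly increasing, because $d/\theta\ge1$.

In the following counts, $m$ is large and all estimates hold up to positive multiplicative constants.
There are $m^d$ multi-indices with $|I|\le m$, hence $m^\theta$ integers $j$ with $|J_j|\le m$; the same
estimate holds if $j$ is required to be even. So, there are $m^{d+\theta}=m^\beta$ pairs $(I,J_j)$ of weight
at most $m$, and again this remains true for even $j$. The other letters of weight at most $m$ are $O(m^d)$
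in number. Lemma~\ref{lem:count} now gives $P_S\preceq\exp(n^\alpha)\preceq Q_S$, and
Equation~\eqref{eq:sandwich} shows that $\gamma_A\simeq\exp(n^\alpha)$. Theorem~\ref{thm:main} is proved.
\qed

\begin{rem}\label{rem:half}
Let $D$ be a division algebra over $\bfk$ which is not finitely generated as a division algebra, and let
$\delta_1,\dots,\delta_d$ be commuting $\bfk$-linear derivations of $D$. {\sl If
$D[\partial_1,\dots,\partial_d]$ is finitely generated, its growth is at least $\exp(\sqrt n)$.} To see
this, take generators $E\cup\{\partial_1,\dots,\partial_d\}$ with $E\subset D$ finite, and let $D_j$ be
the division algebra generated by the sets $\delta^I(E)$ with $|I|\le j$. If $D_j=D_{j+1}$, then $D_j$ is
stable under the derivations, which forces $D_j=D$. So, for each $j\ge1$ there is an element
$z_j\in D_j\setminus D_{j-1}$ which is a combination of words of length at most $j+1$. Since $1$ and $z_j$
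are left linearly independent over $D_{j-1}$, the increasing products of the $z_j$ are linearly
independent over $\bfk$, and Lemma~\ref{lem:count}(2) applies.
\end{rem}

\section{Clifford algebras over a Noetherian base}\label{par:base}

In this section, we prove Theorem~\ref{thm:center}. Let $R$ be as in that statement. A polynomial over $R$
is {\bf primitive} if its coefficients generate the unit ideal. Reducing modulo maximal ideals, one sees
that the primitive elements of $R[t_1,t_2,\dots]$ form a multiplicative set $\Sigma$. We take for $K$ the
localization at $\Sigma$; it is a countable domain. We take $d=1$, $\delta_1=0$ on $K$, and an enumeration
$(c_j)$ of $K$. Let $\Cl$ and $A$ be the algebras of Section~\ref{par:construction}.

\subsection{The ring of scalars}

Set $R_m=R[t_1,\dots,t_m]$ and $R_\infty=R[t_1,t_2,\dots]$. That $K$ is Noetherian is a result of Gilmer
and Heinzer \cite{GH}; we include a proof, since we also need its residue fields.

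\begin{lem}\label{lem:scalars}
The ring $K$ is Noetherian. For every prime ideal $\fa$ of $K$, there is an integer $m$ such that the field
of fractions of $K/\fa$ is the purely transcendental extension $L_0(t_{m+1},t_{m+2},\dots)$, where $L_0$
is the subfield generated by the image of $R_m$.
\end{lem}

\begin{proof}
Set $\fq=\fa\cap R_\infty$. The coefficients of the elements of $\fq$ generate a proper ideal of $R$.
Otherwise, the coefficients of finitely many elements $g_1,\dots,g_r$ of $\fq$ would generate $R$, and for
a variable $t$ that occurs in none of them, $\sum_ig_it^i$ would be a primitive element of $\fq$. So,
$\fq\subset\fm R_\infty$ for some maximal ideal $\fm$ of $R$, generated by $\nu$ elements, say.

The ideals $\fq_m=(\fq\cap R_m)R_\infty$ are prime and increase to $\fq$. A finite strict chain among
them gives, for large $m$, a strict chain of primes of $R_m$ of the same length, contained in $\fm R_m$.
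By Krull's height theorem, this length is at most $\nu$. Hence $\fq=\fq_m$ for some $m$. It follows that
$K/\fa$ is a localization of $(R_m/(\fq\cap R_m))[t_{m+1},t_{m+2},\dots]$, and that $\fa$ is finitely
generated. By Cohen's theorem, a commutative ring whose prime ideals are finitely generated is Noetherian.
\end{proof}

\subsection{The ascending chain condition}

\begin{pro}\label{pro:noetherian}
The algebra $\Cl$ is Noetherian.
\end{pro}

\begin{proof}
Since $\Cl$ has an anti-automorphism, it suffices to treat right ideals. Suppose that $\Cl$ is not right
Noetherian. By Lemma~\ref{lem:scalars}, there is an ideal $\fa$ of $K$ which is maximal among those for
which $\Cl/\fa\Cl$ is not right Noetherian. The module $K/\fa$ has a finite filtration with quotients
$K/\fa_i$, for prime ideals $\fa_i\supset\fa$. Since $\Cl$ is free over $K$, the module $\Cl/\fa\Cl$ has a
filtration with quotients $\Cl/\fa_i\Cl$. One of them is not Noetherian, so $\fa=\fa_i$ is prime.

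Write $\overline K=K/\fa$, $\overline\Cl=\Cl/\fa\Cl$, and $\overline\Cl_n=\Cl_n/\fa\Cl_n$, and let $L$ be
the field of fractions of $\overline K$. By maximality of $\fa$,
\begin{equation}\label{eq:induction}
\overline\Cl/s\overline\Cl\ \text{ is right Noetherian for every non-zero } s\in\overline K .
\end{equation}
Let $m$ be given by Lemma~\ref{lem:scalars}. By Lemma~\ref{lem:choice}, the form induced by $q$ over $L$ is
generic in each rank $n$ such that $m_n>m$: the subfield generated by $L_0$ and the $t_j$ with $j>m$ and
$j\ne m_n$ contains the image of $E_n$. In particular, it is generic in all ranks $n>m$.

Choose a composition series of the finite-dimensional algebra $\overline\Cl_m\otimes_{\overline K}L$, as a
right module over itself, and intersect it with $\overline\Cl_m$. Each successive quotient $M$ of this
filtration of $\overline\Cl_m$ is finitely generated and torsion free over $\overline K$, and
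$M\otimes_{\overline K}L$ is simple. Since $\overline\Cl$ is a free left $\overline\Cl_m$-module, it has a
finite filtration by right ideals with quotients
\[
W=M\otimes_{\overline\Cl_m}\overline\Cl .
\]
Such a module $W$ is finitely generated over $\overline\Cl$. As a $\overline K$-module it is a direct sum
of copies of $M$, so it is torsion free. By Proposition~\ref{pro:generic}, $W\otimes_{\overline K}L$ is a
simple module over $\overline\Cl\otimes_{\overline K}L$.

If $W'$ is a non-zero submodule of $W$, then $W/W'$ is therefore torsion over $\overline K$. Being finitely
generated over $\overline\Cl$, it is killed by a single non-zero element $s$ of the central subring
$\overline K$, and it is Noetherian by~\eqref{eq:induction}. So $W$ is Noetherian. Hence $\overline\Cl$ is
right Noetherian, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:center}}

The algebra $A=\Cl[\partial_1]$ is Noetherian by Proposition~\ref{pro:noetherian}, and it is generated by
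$e_0$, $f_0$ and $\partial_1$ by Lemma~\ref{lem:generation}. The argument of \S~\ref{par:half} uses only
that $\delta_1$ vanishes on $K$, so the growth of $A$ is $\exp(\sqrt n)$. The ring $K$ is central in $A$,
and $A$ is a free $K$-module.

Let $\fp$ be a prime ideal of $R$, and let $L_0$ be the field of fractions of $R/\fp$. The prime ideal
$\fp R_\infty$ contains no primitive polynomial. Thus $\fp K$ is a prime ideal of $K$ above $\fp$, and the
field of fractions of $K/\fp K$ is $L=L_0(t_1,t_2,\dots)$. By freeness, $\fp A\cap R=\fp$. Over $L$, the
form $q$ is generic in every rank, so $\Cl/\fp\Cl$ embeds in the division ring $\Cl\otimes_KL$
(Proposition~\ref{pro:generic}). Therefore $A/\fp A=(\Cl/\fp\Cl)[\partial_1]$ is a domain. \qed

\section{Appendix: two examples}

\subsection{The algebra of Resco and Small}\label{par:RS}

Let $\bfk=\F_p(t_0,t_1,\dots)$, and let $D$ be the field obtained by adjoining the roots $x_i=t_i^{1/p}$.
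There is a $\bfk$-linear derivation of $D$ that maps $x_i$ to $x_{i+1}$. The principal ideal domain
$D[\partial]$ of \cite{RS} is generated by $x_0$ and $\partial$. Give the weight $i+1$ to $x_i$ and the
weight $1$ to $\partial$. Words of length $n$ are combinations of ordered monomials of weight at most $n$,
and the square free monomials in the $x_i$ are linearly independent. By Lemma~\ref{lem:count}, the growth is
$\exp(\sqrt n)$.

The simplest counterpart in characteristic zero is defined over $\bfk=\Q(t_0,t_1,\dots)$, by generators
$e_0$ and $\partial$ and relations
\[
e_ie_j+e_je_i=
\begin{cases}
2(-1)^i\,t_{(i+j)/2}&\text{if $i+j$ is even,}\\
0&\text{if $i+j$ is odd,}
\end{cases}
\]
where $e_{i+1}$ stands for $\partial e_i-e_i\partial$. The quadratic form on the $e_i$ is generic in every
rank, so this algebra is a principal ideal domain, and its growth is $\exp(\sqrt n)$ for the same reason as
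above. The second family of vectors $f_I$ in Section~\ref{par:construction} is what allows one to descend to
the prime field and to vary the growth.

\subsection{Oscillating growth}\label{par:oscillation}

Take $d=1$ in \S~\ref{par:indeterminates}. The functions $P_S$ and $Q_S$ make sense for every subset $S$ of
$\N$, and their values at $n$ depend only on $S\cap[0,n]$. By Lemma~\ref{lem:count},
$P_S\preceq\exp(\sqrt n)$ if $S$ is finite, and $Q_S\succeq\exp(n^{2/3})$ if $S$ is cofinite. We can
therefore choose integers $0=n_0<n_1<n_2<\cdots$, one after the other, so that the set
$S=\bigcup_{i\ge1}(n_{2i-1},n_{2i}]\cap\N$ satisfies
\[
\log P_S(n_{2i-1})\le n_{2i-1}^{1/2+1/i}\quad\text{and}\quad\log Q_S(n_{2i})\ge n_{2i}^{2/3-1/i}
\]
for all $i\ge1$. For every $S$, we also have $\exp(\sqrt n)\preceq\gamma_A\preceq\exp(n^{2/3})$, by the
lower bound of \S~\ref{par:half} and the inequality $P_S\le P_\N$. With Equation~\eqref{eq:sandwich}, we
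obtain a simple principal ideal domain with three generators, over any finite or countable field, for which
\[
\liminf_{n\to\infty}\frac{\log\log\gamma_A(n)}{\log n}=\frac12
\quad\text{and}\quad
\limsup_{n\to\infty}\frac{\log\log\gamma_A(n)}{\log n}=\frac23 .
\]

\end{document}
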